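# Brakke's regularity theorem for anisotropic mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an ε-regularity theorem for integral Brakke flows of anisotropic surface energies, in every dimension and codimension, with anisotropic mobility and subcritical forcing. In codimension one it covers every smooth uniformly convex norm. It follows that unforced unit-density anisotropic flows, including flat flows from non-fattening initial sets, are smooth almost everywhere at almost every time. For oriented flows the estimates hold up to the final time. An example shows that, in contrast with ordinary mean curvature flow, this last statement can fail without an orientation.

## 1. Introduction

### 1.1 Previous results

Brakke's theorem [Br] says that a weak mean curvature flow close to a multiplicity-one plane is smooth. It was extended to forced flows by Kasai and Tonegawa [KT, To2]. Regularity up to the final time is due to White [Wh1] for smooth flows and to Stuvard and Tonegawa [ST] in general. De Philippis, Gasparetto and Schulze [DGS] found a short proof.

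All these results concern the area functional. The proofs in [KT, Wh1, ST, DGS] rest on Huisken's monotonicity formula, and [DGS] also uses the maximum principle. For anisotropic energies the monotonicity formula fails already for static surfaces [Al1]. In higher codimension the linearized flow is moreover a coupled system, so the maximum principle is unavailable.

The static anisotropic problem was solved recently. After work of De Philippis–Pigati [DP] and Firester–Tsiamis [FT], the anisotropic Michael–Simon inequality was proved in general by De Philippis, Gennaioli, Pigati and Rindler [DGPR]. Building on [Al2, DT, FT], De Rosa, Firester and Tsiamis [DFT] proved the anisotropic Allard theorem under the condition (QEC) below.

For flows there are existence theorems in codimension one. Tonegawa [To1] treated almost every level set of the level-set flow. Antonini, De Rosa, Morini and Stuvard [ADMS] constructed unit-density anisotropic Brakke flows from non-fattening sets of finite perimeter. To my knowledge, no analogue of Brakke's theorem was known for anisotropic flows, even for surfaces in $\mathbb R^3$ and energies close to area. We prove it here under the ellipticity condition of the static theorem.

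### 1.2 Setting

Fix $1\le m<d$. Let $G$ be the Grassmannian of $m$-planes in $\mathbb R^d$, each identified with its orthogonal projection. Let $F:G\to(0,\infty)$ be smooth. Define matrices $\mathcal B(T)$ and $\mathcal K(T)$ by
$$\mathcal B(T):L=\frac{d}{ds}\Big|_{s=0}F\big((I+sL)T\big)\operatorname{Jac}\big((I+sL)|_T\big),\qquad \mathcal K(T)=F(T)I-\mathcal B(T).\tag{1.1}$$
We assume the *quadratic exposed condition* of Jakimiuk, Kolasiński and Leśniak (see [DFT, §2]).

**(QEC)** There is $c>0$ such that for every $S\in G$ some matrix $L_S$ satisfies $|L_S|=1$, $L_SS=0$, and $\mathcal B(T):L_S\ge c|T-S|^2$ for all $T\in G$.

This holds in a $C^2$-neighbourhood of area and for many other integrands [DT, DFT]. In codimension one it holds whenever $F(\nu^\perp)=\varphi(\nu)$ for a smooth uniformly convex norm $\varphi$. Indeed, then $\mathcal K=\nu\otimes D\varphi(\nu)$, and for $S=e^\perp$,
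$$\mathcal B(T):\big(D\varphi(e)\otimes e\big)=\varphi(\nu)\varphi(e)-\big(D\varphi(e)\cdot\nu\big)\big(D\varphi(\nu)\cdot e\big)\ge c|T-S|^2 .$$

The *mobility* $\mathcal M$ is any smooth map from $G$ to the symmetric positive definite $d\times d$ matrices.

**Definition.** A *flow* in $U\times(t_-,t_+)$ with forcing $f$ is a measurable family of integral $m$-varifolds $V_t$ in $U$, given for a.e. $t$, with the following properties. Write $\mu_t$ for the weight, $\theta_t$ for the multiplicity and $T$ for the tangent plane. The measure $\mu=\mu_t\,dt$ is Radon, $f\in L^2_{loc}(\mu)$, and there is $H\in L^2_{loc}(\mu)$ such that, for a.e. $t$,
$$\int \mathcal B(T):DX\,d\mu_t=-\int H\cdot X\,d\mu_t\qquad\text{for all }X\in C^1_c(U;\mathbb R^d).\tag{1.2}$$
With $v=\mathcal M(T)H+f$, every nonnegative $\phi\in C_c^1(U\times(t_-,t_+))$ satisfies
$$\int\big(F(T)\,\partial_t\phi+v\cdot\mathcal K(T)\nabla\phi-\phi\,H\cdot v\big)\,d\mu\ge0.\tag{1.3}$$

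This is Brakke's inequality in distributional form. It covers classical integral Brakke flows and the flows of [ADMS]. We do not assume that $H$ is perpendicular to $T$. We put $\mu^F_t=F(T)\mu_t$ and $\Sigma=\operatorname{spt}\mu$.

A flow is *oriented* if there is a weakly continuous family of $m$-currents $\Gamma_t$, without boundary in $U$, such that for a.e. $t$ the current $\Gamma_t$ is integer rectifiable, with multiplicity at most $\theta_t$ and congruent to $\theta_t$ mod 2 (compare [Wh2]). Smooth flows of properly immersed oriented submanifolds are oriented. So are flows of reduced boundaries of sets that move continuously in $L^1_{loc}$.

Let $|(x,t)|=\max(|x|,|t|^{1/2})$ and $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. Disks in a reference plane $S$ are denoted $D_r(y)$. The centre is omitted when it is $0$. Fix $p,q\in[2,\infty)$ with
$$\gamma:=1-\frac mp-\frac2q>0,\qquad\text{and put}\qquad \|f\|=\Big(\int\Big(\int|f|^p\,d\mu_t\Big)^{q/p}dt\Big)^{1/q}.$$
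Constants may always depend on $m,d,F,\mathcal M,p,q$.

### 1.3 Results

**Theorem A (ε-regularity).** *For every $\Lambda<\infty$ and $\delta\in(0,1)$ there are $\varepsilon_0>0$ and $C$ with the following property. Let $S\in G$ and $0<\varepsilon\le\varepsilon_0$, and let a flow in $Q_1$ satisfy:*

- (a) *$\mu_t(B_1)\le\Lambda$ for a.e. $t$;*
- (b) *$\mu_t^F(B_1)\le(2-\delta)F(S)\omega_m$ for a set of times $t<-\frac12$ of positive measure;*
- (c) *$\mu\big(B_{1/2}\times(\frac12,1)\big)>0$;*
- (d) *$\big(\int_{Q_1}|S^\perp x|^2d\mu\big)^{1/2}+\|f\|\le\varepsilon$.*

*Put $t_*=1$ if the flow is oriented, and $t_*=\frac14$ otherwise. Then in $B_{1/2}\times(-\frac14,t_*)$ the set $\Sigma$ is the graph of a function $u:D_{1/2}\times(-\frac14,t_*)\to S^\perp$, and for a.e. $t$ the varifold $V_t$ is this graph with multiplicity one. Moreover $|u|+|Du|\le C\varepsilon$, and for all $Z=(y,t)$ and $Z'=(y',t')$,*
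$$|u(Z')-u(Z)-Du(Z)(y'-y)|+|Z'-Z|\,|Du(Z')-Du(Z)|\le C\varepsilon|Z'-Z|^{1+\gamma}.\tag{1.4}$$
*If $f=0$, the graph is a smooth classical solution, and each derivative of $u$ is bounded by a constant times $\varepsilon$ on $D_{1/4}\times(0,t_*)$.*

The mass is bounded at one scale only: no density bounds at smaller scales are assumed. For smooth oriented flows the theorem gives a curvature estimate up to the final time, an anisotropic counterpart of White's theorem. For a static varifold, the choice $f=-\mathcal MH$ gives a form of the anisotropic Allard theorem.

Call a point of $\Sigma$ *regular* if, in a space-time neighbourhood of it, the flow is a multiplicity-one $C^{1,\gamma}$ graph as above, smooth when $f=0$.

**Theorem B (partial regularity).** *Consider any flow with $\|f\|$ locally finite. For a.e. $t$, and $\mathcal H^m$-a.e. $x$ with $(x,t)\in\Sigma$, either $\theta_t(x)\ge2$ or $(x,t)$ is regular. In particular, almost every time slice of the singular set of a unit-density flow is $\mathcal H^m$-null.*

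**Corollary C.** *Let $\varphi$ and $\mathfrak m$ be norms on $\mathbb R^d$, smooth away from $0$, with $\varphi$ uniformly convex. Let $E_0$ have finite perimeter and be non-fattening in measure in the sense of [ADMS]. Let $E(t)$ be the flat flow from $E_0$ with surface tension $\varphi$ and mobility $\mathfrak m$. Then the space-time interface $\operatorname{spt}D_{x,t}\chi_E$ is a smooth solution of anisotropic mean curvature flow outside a closed set, almost every time slice of which is $\mathcal H^{d-1}$-null.*

**Theorem D (failure of end-time regularity).** *Let $m=1$, $d=3$ and $F\equiv1$. There is a smooth mobility such that, for every $\varepsilon>0$, some unit-density flow with $f=0$ satisfies (a)–(d) with $\Lambda=3$ and $\delta=\frac12$, has equality in (1.3), and has a triple junction that converges to the origin as $t\uparrow1$.*

Thus the end-time theorems of [ST, DGS] do not extend to all anisotropic flows. The mobility in the example is not scalar. I do not know whether the orientation can be dropped for scalar mobilities.

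### 1.4 Method

The overall scheme is the blow-up method of [Br, KT], with multiplicity one passed from scale to scale by compactness, as in [DFT]. The main new step is Proposition 4.2. It shows, without monotonicity, that a flow at $L^2$-distance $\varepsilon$ from a multiplicity-one plane dissipates only $O(\varepsilon^2)$ energy, including the defect in Brakke's inequality. At order $\varepsilon$ that inequality therefore becomes an identity for test functions of either sign. As a result we need neither a linear $L^\infty$ height bound nor a Lipschitz approximation.

Besides standard geometric measure theory and linear PDE theory, the proof of Theorem A uses two external results. They are stated in §2.2.

## 2. Preliminaries

### 2.1 Adapted coordinates

By (1.1), $\mathcal B(T)=\mathcal B(T)T$ and $T\mathcal B(T)=F(T)T$. Hence, for $S\in G$, the map $P=\mathcal B(S)^*/F(S)$ is a projection onto $S$, in general oblique. We use the coordinates
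$$y=Px\in S,\qquad z=S^\perp x\in S^\perp,\qquad x=y+(I-P)z.$$
Put $\tau=|T-S|$, and let $J(T)$ be the Jacobian of $P|_T$.

For $\xi\in\operatorname{Hom}(S,S^\perp)$ let $T_\xi=\{z=\xi y\}$ and $\Phi(\xi)=F(T_\xi)/J(T_\xi)$. The map $I+s(I-P)\xi'P$ preserves $y$ and sends $T_\xi$ to $T_{\xi+s\xi'}$. Therefore
$$\mathcal B(T_\xi):(I-P)\xi'P=J(T_\xi)\,D\Phi(\xi)[\xi'].\tag{2.1}$$
Since $P(I-P)=0$, this gives $D\Phi(0)=0$. Put $\mathbb A=D^2\Phi(0)$. Define $\xi(T)=\xi$ if $T=T_\xi$ with $|\xi|\le1$, and $\xi(T)=0$ otherwise.

**Lemma 2.1.** *Uniformly in $S$ and $T$, and for unit $e\in S^\perp$,*
$$F(T)=F(S)J(T)+O(\tau^2),\tag{2.2}$$
$$\mathcal K(T)P^*=O(\tau),\qquad S\,\mathcal K(T)P^*=O(\tau^2),\tag{2.3}$$
$$\mathcal B(T)e=F(S)P^*\xi(T)^*e+O(\tau^2),\tag{2.4}$$
$$\mathcal B(T):(I-P)\xi'P=\mathbb A[\xi(T),\xi']+O(\tau^2|\xi'|).\tag{2.5}$$
*Moreover $PL_S=0$, and $\mathbb A[a\otimes b,a\otimes b]\ge c|a|^2|b|^2$ for $a\in S^\perp$ and $b\in S$.*

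*Proof.* In (2.2)–(2.5) only small $\tau$ matters. Formulas (2.2) and (2.5) follow from (2.1) and $D\Phi(0)=0$. For (2.3), use $\mathcal K(S)P^*=0$ and $S\mathcal K(T)=(S-T)\mathcal K(T)$. The vector $e-P^*\xi^*e$ is normal to $T_\xi$, so $\mathcal B(T_\xi)e=\mathcal B(T_\xi)P^*\xi^*e$. This gives (2.4).

By (2.4), $\mathcal B(T_\xi):L_S=F(S)\sum_i e_i\cdot\xi PL_Se_i+O(|\xi|^2)$, where $(e_i)$ is an orthonormal basis of $S^\perp$. This is nonnegative for all $\xi$, so $PL_S=0$.

Consequently $L_S$ agrees on $T_\xi$ with $(I-P)\ell\xi P$, where $\ell=S^\perp L_S|_{S^\perp}$. Now (QEC) and (2.1) give $\mathbb A[\xi,\ell\xi]\ge c|\xi|^2$. So for unit $b\in S$, the symmetric form $(a,a')\mapsto\mathbb A[a\otimes b,a'\otimes b]$ is nondegenerate. Its signature is then constant on the compact connected manifold of pairs $(S,\pm b)$. At a minimum point $S$ of $F$ we have $P=S$ and $\Phi(\xi)\ge F(S)\sqrt{\det(I+\xi^*\xi)}$, with equality at $0$. The form is positive definite there, and hence everywhere. ∎

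Test (1.2) with $X=\zeta^2L_Sz$. Since $\mathcal B(T)^*L_S=O(\tau)$, (QEC) and Young's inequality give the Caccioppoli inequality (compare [Al2, DT, DFT]):
$$\int\zeta^2\tau^2\,d\mu_t\le C\int\big(\zeta^2|H||z|+|\nabla\zeta|^2|z|^2\big)\,d\mu_t .\tag{2.6}$$

### 2.2 Two external results

**Michael–Simon inequality** [DGPR, Theorem 1.6]. *Suppose that every matrix in the convex hull of $\mathcal B(G)$ has rank at least $m$. Then every nonzero integral varifold $V$ in $\mathbb R^d$ with finite mass and finite $F$-first variation satisfies*
$$\|V\|(\mathbb R^d)^{1-1/m}\le C\,\|\delta_FV\|(\mathbb R^d).\tag{2.7}$$

The hypothesis follows from (QEC). Indeed, if an average $\int\mathcal B\,d\sigma$ vanishes on some $S^\perp$, pairing it with $L_S$ shows that $\sigma=\delta_S$.

Applying (2.7) to $V_t\llcorner\{\psi>s\}$ and integrating in $s$ gives the usual functional form: for $0\le\psi\in C^1_c(U)$,
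$$\|\psi\|_{L^{m/(m-1)}(\mu_t)}\le C\int\big(|T\nabla\psi|+\psi|H|\big)\,d\mu_t.\tag{2.8}$$
The exponent is $\infty$ when $m=1$.

**Uniform polyconvexity** [DFT, §2.1], based on [DLY]. *Under (QEC) there is $\alpha>0$ such that $F-\alpha$, viewed as an even function on unit simple $m$-vectors, extends to a convex, positively one-homogeneous function on $\bigwedge_m\mathbb R^d$.*

This is elementary in codimension one, and we use it only for the end-time statement. Orient $S$ by $\vec S$, and add $\alpha\vec S$ to a subgradient of the extension at $\vec S$. This gives an $m$-covector $\omega$ with $|\omega|\le C$, $\langle\omega,\vec S\rangle=F(S)$ and
$$F(T)\ge\langle\omega,\vec T\rangle+c\tau^2\qquad\text{for both orientations }\vec T\text{ of every }T.\tag{2.9}$$

### 2.3 The dissipation measure

By (1.3), the formula
$$\int\phi\,d\mathcal D=\int\big(F\,\partial_t\phi+v\cdot\mathcal K\nabla\phi\big)\,d\mu\tag{2.10}$$
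defines a signed Radon measure $\mathcal D\ge(H\cdot v)\mu$, supported in $\Sigma$. For a fixed large constant $C_0$, put $\lambda=\mathcal D+C_0|f|^2\mu$. Then
$$(|H|^2+|v|^2+|f|^2)\mu+|\mathcal D|\le C\lambda.$$

Call $t$ *good* if (1.2) holds with $H\in L^2_{loc}(\mu_t)$, if $\lambda(U\times\{t\})=0$, and if for all $\phi\in C^1_c$,
$$\mu_t^F(\phi(\cdot,t))=\int_{U\times(t_-,t)}\big(F\,\partial_t\phi+v\cdot\mathcal K\nabla\phi\big)\,d\mu-\int_{U\times(t_-,t)}\phi\,d\mathcal D.\tag{2.11}$$
Almost every time is good, by Lebesgue differentiation applied to a countable dense set of test functions. On the good times, $\mu_t^F$ is weakly continuous and $\operatorname{spt}\mu_t\times\{t\}\subset\Sigma$. **From now on, time slices are taken only at good times.**

Taking $\phi=\zeta^2$ and using Young's inequality gives, for $s<t$,
$$\mu_t^F(\zeta^2)-\mu_s^F(\zeta^2)+\tfrac12\int_{U\times(s,t)}\zeta^2d\lambda\le C\int_{U\times(s,t)}\big(|\nabla\zeta|^2+|\zeta\partial_t\zeta|+\zeta^2|f|^2\big)d\mu.\tag{2.12}$$

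Parabolic rescaling from $Q_r$ to $Q_1$ preserves flows. It multiplies $\lambda$ and $\int|f|^2d\mu$ by $r^{-m}$, and $\|f\|$ by $r^\gamma$.

### 2.4 Counting functions

Suppose that a flow has been restricted to $B_R$ and that $|x-Px|\le\sigma$ on its support. Then functions whose support in the variable $y$ is compact in $D_{R-\sigma}$ are admissible test functions, after multiplication by a cutoff that does not change them near $\Sigma$. For $g\in C^1(\mathbb R^d)$ put
$$N_g(y,t)=\sum_{Px=y}\theta_t(x)g(x),\qquad N=N_1 .$$
By the area formula, $N_g\,dy=P_\#(gJ\mu_t)$. The function $N$ is integer valued.

Test (1.2) with $g(x)Y(y)$, where $Y$ takes values in $S$. By (2.2) and (2.3),
$$F(S)\int N_g\operatorname{div}Y\,dy=-\int(gH+\mathcal B\nabla g)\cdot Y\,d\mu_t+O\Big(\int|g|\tau^2|DY|\,d\mu_t\Big).\tag{2.13}$$

Fix a radial mollifier $\rho\in C_c^\infty(D_1)$ that is positive on $\overline D_{1/2}$, and put $\rho_r=r^{-m}\rho(\cdot/r)$. The next lemma is a version of Allard's strong constancy lemma [Al2].

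**Lemma 2.2.** *Let $D_{2r}(y_0)\Subset D_{R-\sigma}$ and*
$$a=\int_{P^{-1}D_{2r}(y_0)}\big(|g|\tau^2+r|g||H|+r|T\nabla g|\big)\,d\mu_t .$$
*Then for all $s>0$,*
$$\big|\{y\in D_r(y_0):|N_g(y)-N_g*\rho_r(y_0)|>s\}\big|\le Ca/s.$$
*In particular, for $g=1$ we have $r^m\operatorname{dist}(N*\rho_r(y_0),\mathbb Z)\le Ca$. If $N$ takes only even values, $\mathbb Z$ can be replaced by $2\mathbb Z$.*

*Proof.* Take $r=1$ and $y_0=0$. By (2.13), $|\int N_g\operatorname{div}Y|\le Ca\|DY\|_\infty$ for $Y\in C_c^1(D_2)$. By Hahn–Banach, $\nabla N_g=\operatorname{div}E$ in $D_2$ for a matrix-valued measure $E$ of mass at most $Ca$. After mollifying, we may assume that $N_g$ is smooth, that $E\in C_c^\infty$, and that the equation holds in $D_{3/2}$.

Let $w=\Delta^{-1}\operatorname{div}\operatorname{div}E$. Then $|\hat w|\le Ca$, and the Calderón–Zygmund estimate gives $|\{|w|>s\}|\le Ca/s$. The function $N_g-w$ is harmonic in $D_{3/2}$, with gradient $\operatorname{div}E-\nabla w$. Convolving this gradient with a fixed radial bump and using the mean value property gives $|\nabla(N_g-w)|\le Ca$ in $D_1$. Also $|\int w\rho|\le Ca$. Hence $|N_g-\int N_g\rho|\le|w|+Ca$ in $D_1$, which proves the lemma. ∎

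## 3. Clearing out and flat limits

The first lemma is the anisotropic form of Brakke's clearing-out lemma. We prove it by a De Giorgi iteration.

**Lemma 3.1.** *There is $\varepsilon_*>0$ such that a flow in $B_1\times(-1,0)$ with $\|f\|\le1$ and $\int(1+|f|^2)\,d\mu\le\varepsilon_*$ has $\mu\big(B_{1/2}\times(-\frac14,0)\big)=0$.*

*Proof.* Write $Q_R^-=B_R\times(-R^2,0)$. Let $R_k=\frac12+2^{-k-2}$, $R_k'=\frac12(R_k+R_{k+1})$ and
$$W_k=\sup_{-R_k^2<t<0}\mu_t(B_{R_k})+\int_{Q^-_{R_k}}|H|^2d\mu .$$
By (2.12), $W_0\le C\varepsilon_*$ and
$$W_{k+1}\le C4^k\int_{Q^-_{R_k'}}(1+|f|^2)\,d\mu .\tag{3.1}$$

Suppose that $W_k\le c'2^{-km}$, with $c'$ a small constant. Let $\mathcal T$ be the set of $t\in(-R_k^2,0)$ with $\mu_t(B_{R_k'})>0$. For $t\in\mathcal T$ put $a(r)=\mu_t(B_r)$ and $h(t)=\int_{B_{R_k}}|H|^2d\mu_t$. Applying (2.7) to $V_t\llcorner B_r$ gives
$$a^{1-1/m}\le C\big(a'+(ah)^{1/2}\big)\qquad\text{for a.e. }r\in(R_k',R_k).$$
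We cannot have $Ca'\ge\frac12a^{1-1/m}$ for almost all these $r$, since integration would give $a(R_k)>c'2^{-km}$. So $a(r)^{1-2/m}\le Ch(t)$ for some such $r$. Consequently, for every $s\ge\max(0,1-2/m)$,
$$\mu_t(B_{R_k'})^s\le Ch(t)W_k^{s-1+2/m},\qquad\text{and so}\qquad\int_{\mathcal T}\mu_t(B_{R_k'})^s\,dt\le CW_k^{s+2/m}.$$

The choice $s=1$ gives $\mu(Q^-_{R_k'})\le CW_k^{1+2/m}$. The choice $s=(1-2/p)/(1-2/q)$ is allowed because $p>m$. With Hölder's inequality it gives
$$\int_{Q^-_{R_k'}}|f|^2d\mu\le CW_k^{(s+2/m)(1-2/q)}=CW_k^{1+\beta},\qquad\beta=2\gamma/m.$$
By (3.1), $W_{k+1}\le C4^kW_k^{1+\beta}$.

Choose $b\ge2^m$ with $b^\beta\ge4$. If $\varepsilon_*$ is small, induction gives $W_k\le W_0b^{-k}$ for all $k$. Hence $W_k\to0$. ∎

When $S_j\to S$, we use for the $j$-th flow the coordinates adapted to $S_j$. We identify $S_j$ with $S$, and $S_j^\perp$ with $S^\perp$, by isometries converging to the identity.

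Let $c_1=\min F/\max J$, where the maximum is over all $S$ and $T$. Thus $c_1\le\min F$ and $P_\#\mu_t^F\ge c_1N\,dy$.

**Lemma 3.2.** *Let $\mu^j$ be flows in $Q_1$ with $\mu_t^j(B_1)\le\Lambda$. Suppose that $S_j\to S$ and $\|f_j\|+\int|S_j^\perp x|^2d\mu^j\to0$. Along a subsequence the following hold.*

(i) *For each $R<1$, $\sup\{|S^\perp x|:(x,t)\in\Sigma^j,\ |x|\le R,\ t\ge-R\}\to0$.*

(ii) *There is a nonincreasing $\vartheta:(-1,1)\to\{0,1,2,\dots\}$ with the following property. If $t_j\to t\in(-1,1]$ and $\bar\mu$ is a weak limit of $\mu^{j,F}_{t_j}$ in $B_1$, then, with $\vartheta(1+)=0$,*
$$\vartheta(t+)F(S)\,\mathcal H^m\llcorner S\ \le\ \bar\mu\ \le\ \vartheta(t-)F(S)\,\mathcal H^m\llcorner S .$$

(iii) *Suppose that the flows are oriented and that $\vartheta=1$ on some interval. Then for large $j$ there is an odd integer $k_j$ such that $P_\#(\Gamma^j_t\llcorner B_{7/8})=k_j[\![S_j]\!]$ in $D_{3/4}$ for $t>-\frac78$. In particular $\bar\mu\ge c_1\mathcal H^m\llcorner D_{3/4}$ in (ii) when $t>-\frac78$.*

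*Proof.* By Hölder's inequality, $\int|f_j|^2d\mu^j\to0$. Also $\mu^j(\{|S^\perp x|>\sigma\})\to0$ for each $\sigma>0$. So (i) follows from Lemma 3.1, applied at a fixed small scale.

For $\zeta\in C^1_c(B_1)$, (2.12) gives, uniformly in $s<t$,
$$\mu_t^{j,F}(\zeta^2)\le\mu_s^{j,F}(\zeta^2)+C_\zeta(t-s)+o(1).\tag{3.2}$$
By Helly's theorem we may assume that $\mu_t^{j,F}\rightharpoonup F(S)\sigma_t$ for a.e. $t$, where $\sigma_t$ is a measure on $D_1$. By (2.12), $\int|H|^2d\mu^j$ is locally bounded. Then (2.6) shows that $\int\tau^2d\mu^j\to0$ locally. So we may assume that $\int\tau^2d\mu^j_t\to0$ locally for a.e. $t$.

Fix $R<1$. By Fatou's lemma, for a.e. $t$ there is a further subsequence along which $\int_{B_R}|H|^2d\mu_t^j$ is bounded. Along it, $N^jdy\rightharpoonup\sigma_t$ in $D_R$ by (2.2). We may also assume that $|H|\mu_t^j\rightharpoonup h$, and the $L^2$ bound gives $h\ll\sigma_t$.

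By (2.13), $|D\sigma_t|\le Ch$. Hence $\sigma_t$ has a $BV_{loc}$ density. Since $h\ll\sigma_t$, this density is in $W^{1,1}_{loc}$. Lemma 2.2 gives
$$\operatorname{dist}(\sigma_t*\rho_r(y),\mathbb Z)\le Cr^{1-m}h(\overline D_{2r}(y)),$$
and the right side tends to $0$ with $r$ for a.e. $y$. So the density is integer valued, and therefore equals a constant $\vartheta(t)$.

By (3.2), $\vartheta(t)-\vartheta(s)\le C(t-s)$ for a.e. $s<t$. Being integer valued, $\vartheta$ is nonincreasing after modification on a null set. Comparing $t_j$ with nearby fixed times in (3.2) now proves (ii).

In (iii), part (i) and the constancy theorem show that the projected current is a multiple of $[\![S_j]\!]$ in $D_{3/4}$. The multiple is continuous in $t$ and is an integer for a.e. $t$, so it is a constant $k_j$. We have $N^j\equiv k_j$ mod 2 almost everywhere. If $k_j$ were even for infinitely many $j$, the preceding argument with $2\mathbb Z$ would make $\vartheta$ even. So $k_j$ is odd for large $j$, and $N^j\ge1$ a.e. ∎

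Put $c_0=2^{-m-1}c_1\omega_m$.

**Definition.** Let $X=(x_0,t_0)$, and let the flow be defined in $Q_r(X)$. The triple $(X,r,S)$ is *$\varepsilon$-flat* if, for $|t-t_0|<r^2$,
$$\mu_t^F(\overline B_{r/2}(x_0))\ge c_0r^m,\qquad\mu_t^F(B_r(x_0))\le\tfrac32F(S)\omega_mr^m,\tag{3.3}$$
and if, with the norm of $f$ taken on $Q_r(X)$,
$$r^{-m-4}\int_{Q_r(X)}|S^\perp(x-x_0)|^2d\mu\le\varepsilon^2,\qquad r^\gamma\|f\|\le\varepsilon .$$

For a sequence with $(0,1,S_j)$ $\varepsilon_j$-flat and $\varepsilon_j\to0$, (3.3) forces $\vartheta\equiv1$ in Lemma 3.2. Arguing by contradiction, we obtain the following.

**Corollary 3.3.** *Let $\sigma>0$. If $(0,1,S)$ is $\varepsilon$-flat and $\varepsilon$ is small depending on $\sigma$, then*
$$|z|\le\sigma\quad\text{on }\Sigma\cap\big(B_{7/8}\times(-\tfrac78,1)\big),\tag{3.4}$$
$$\Big|\mu_t^F(\phi)-F(S)\int_S\phi\,d\mathcal H^m\Big|\le\sigma\operatorname{Lip}\phi\qquad\text{for }|t|\le\tfrac78\text{ and }\operatorname{spt}\phi\subset B_{7/8}.\tag{3.5}$$

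## 4. The dissipation estimate

In this section counting functions refer to the flow restricted to $B_{7/8}$. The next lemma uses a stopping-time argument in the spirit of the Lipschitz approximations of [Br, Al2]. Its essential feature is that the coefficient of $|H|^2$ is arbitrarily small.

**Lemma 4.1.** *Let $\kappa>0$. If $(0,1,S)$ is $\varepsilon$-flat and $\varepsilon$ is small depending on $\kappa$, then for $|t|<\frac34$,*
$$\int_{D_{1/2}}|N-1|\,dy+\int_{B_{3/4}}\tau^2d\mu_t\le\int_{B_{7/8}}\big(\kappa|H|^2+C_\kappa|z|^2\big)\,d\mu_t .$$

*Proof.* Let $\sigma<\frac1{100}$, to be chosen. Define measures on $S$ by
$$\mathsf e=P_\#(\tau^2\mu_t\llcorner B_{3/4}),\qquad\mathsf h=P_\#(|H|^2\mu_t\llcorner B_{3/4}).$$
We claim that
$$\int_{D_{1/2}}|N-1|\,dy\le C_\sigma\,\mathsf e(S)+C\sigma^2\,\mathsf h(S),\tag{4.1}$$
with $C$ independent of $\sigma$. The lemma follows by choosing $C\sigma^2\le\kappa/2$ and then applying (2.6) and Young's inequality to $\mathsf e(S)$.

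For small $\varepsilon$, Corollary 3.3 gives $|x-Px|\le\frac1{20}$ on the support. Together with (2.2), it also gives
$$|N*\rho_r(y)-1|\le\tfrac14+C\sigma^{-m}\mathsf e(S)\qquad\text{for }y\in D_{1/2},\ \sigma\le r\le20\sigma .$$
If the last term is at least $\frac14$, then (4.1) follows from the mass bound (3.3). So assume that it is less than $\frac14$.

Let $y\in D_{1/2}$ be a Lebesgue point of $N$ with $N(y)\ne1$. By continuity there is a largest $r=r(y)<\sigma$ with $|N*\rho_r(y)-1|=\frac12$. Then $N*\rho_{20r}(y)\le\frac32$, so
$$\int_{D_{10r}(y)}(N+1)\,dy\le Cr^m.\tag{4.2}$$
Write $D=D_{2r}(y)$. By (2.2) and (4.2), $\mu_t(P^{-1}D)\le C(r^m+\mathsf e(D))$. The number $N*\rho_r(y)$ is at distance $\frac12$ from $\mathbb Z$. So Lemma 2.2 and Cauchy–Schwarz give
$$r^m\le C\,\mathsf e(D)+Cr\big(r^m+\mathsf e(D)\big)^{1/2}\mathsf h(D)^{1/2}.$$
Hence $r^m\le C\big(\mathsf e(D)+\sigma^2\mathsf h(D)\big)$.

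By Vitali's lemma, choose disjoint disks $D_{2r_i}(y_i)$ of this kind such that the disks $D_{10r_i}(y_i)$ cover almost all of $\{N\neq1\}\cap D_{1/2}$. Summing (4.2) proves (4.1). ∎

**Proposition 4.2.** *If $(0,1,S)$ is $\varepsilon$-flat and $\varepsilon>0$ is small enough, then $\lambda(Q_{1/8})\le C\varepsilon^2$.*

*Proof.* Take a cutoff $\phi(y,t)\ge0$, supported in $D_{1/2}\times(-\frac14,\frac14)$ and equal to $1$ on $D_{1/4}\times(-\frac1{16},\frac1{16})$. We have $\iint\partial_t\phi\,dy\,dt=0$. So (2.10), (2.2) and (2.3) give
$$\lambda(Q_{1/8})\le\int\phi\,d\lambda\le C\int_{-1/4}^{1/4}\Big(\int_{D_{1/2}}|N-1|\,dy+\int_{B_{3/4}}\big(\tau^2+|v|\tau+|f|^2\big)d\mu_t\Big)dt .$$
By Young's inequality and Lemma 4.1, for each $\kappa>0$ there is $\bar\varepsilon>0$ such that $\bar\varepsilon$-flatness implies
$$\lambda(Q_{1/8})\le\kappa\,\lambda(Q_{7/8})+C_\kappa\int_{Q_1}(|z|^2+|f|^2)\,d\mu .\tag{4.3}$$

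We remove the first term on the right by an absorption argument like Simon's [Si], stopped at the scale where flatness is lost. The constant $\kappa$ will be fixed below. By Corollary 3.3 we may decrease $\bar\varepsilon$ so that $\bar\varepsilon$-flatness of $(0,1,S)$ also implies:

- (3.4) with $\sigma=10^{-3}$;
- (3.3) for $(X,\frac18,S)$ whenever $X\in S\times\mathbb R$ and $|X|\le\frac12$.

Let $r_k=8^{-k}$, and let $n$ be the largest integer with $r_n^{-m-4}\varepsilon^2\le\bar\varepsilon^2$. For small $\varepsilon$ we have $n\ge1$. By induction on $k$, the triple $(X,r_k,S)$ is $\bar\varepsilon$-flat for $1\le k\le n$ and all $X\in S\times\mathbb R$ with $|X|\le\frac12$.

Put $s_k=\frac18+\sum_{i=1}^{k-1}r_i<\frac12$ and
$$G_k=\sup\{\lambda(Q_{r_k/8}(X)):X\in S\times\mathbb R,\ |X|\le s_k\}.$$
Let $k\le n$ and let $X$ be admissible for $G_k$. By (3.4), the set $\Sigma\cap Q_{7r_k/8}(X)$ is covered by $n_0=n_0(m)$ cylinders $Q_{r_{k+1}/8}(X_i)$ with $X_i\in S\times\mathbb R$ and $|X_i|\le s_{k+1}$. The rescaled form of (4.3) therefore gives
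$$G_k\le\kappa n_0\,G_{k+1}+C_\kappa8^{4k}\varepsilon^2\qquad(1\le k\le n).$$

Fix $\kappa$ by $\kappa n_0=8^{-m-4}$. By (2.12), $G_{n+1}\le C$. Hence, using the maximality of $n$,
$$G_1\le C8^{-(m+4)n}+C\varepsilon^2\sum_{k\ge1}8^{-mk}\le C\varepsilon^2 .$$
One more finite covering gives $\lambda(Q_{1/8})\le CG_1$. ∎

## 5. Improvement of flatness

**Proposition 5.1.** *There are $\eta\in(0,\frac18]$, $\varepsilon_1,\kappa_1>0$ and $C$ with the following property. Let $(0,1,S)$ be $\varepsilon$-flat, with $0<\varepsilon\le\varepsilon_1$ and $\|f\|\le\kappa_1\varepsilon$. Let $t'=0$, or let the flow be oriented and $0\le t'\le1-\eta^2$. Let $\tilde S\in G$ satisfy $|\tilde S-S|\le\frac12$. Then there are $x'\in\tilde S^\perp$ and $S'\in G$ such that*
$$|x'|+|S'-S|\le C\varepsilon\qquad\text{and}\qquad\big((x',t'),\eta,S'\big)\text{ is }\eta^\gamma\varepsilon\text{-flat}.$$

*Proof.* The constants $\eta$ and $C$ are determined by linear estimates in Step 4. Consider any sequence of data as in the statement, with $\varepsilon_j\to0$ and $\|f_j\|=o(\varepsilon_j)$. It suffices to prove the conclusion for large $j$ along a subsequence. We may assume that $S_j\to S$ and $t_j'\to t'$, and that Lemma 3.2 applies with $\vartheta\equiv1$. Put $\Omega=D_1\times(-1,1)$.

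For $R<1$, cover $\Sigma^j\cap Q_R$ by finitely many small cylinders of fixed radius centred on $S_j\times\mathbb R$. For large $j$, their eightfold enlargements are $C_R\varepsilon_j$-flat. Proposition 4.2 therefore gives $\lambda^j(Q_R)\le C_R\varepsilon_j^2$ for every $R<1$. Applying Lemma 4.1 in the same cylinders, we get
$$|\mathcal D^j|(Q_R)+\int_{Q_R}\big(|H|^2+|v|^2+\tau^2\big)d\mu^j+\int_{-R^2}^{R^2}\int_{D_R}|N^j-1|\,dy\,dt\le C_R\varepsilon_j^2.\tag{5.1}$$

**Step 1: the linearized system.** The measures $\mu^j$ converge weakly to $dy\,dt$ on $\Omega$. By (5.1), along a subsequence,
$$\frac z{\varepsilon_j}\mu^j\rightharpoonup w\,dy\,dt,\qquad\frac{\xi(T)}{\varepsilon_j}\mu^j\rightharpoonup\bar\xi\,dy\,dt,\qquad\frac H{\varepsilon_j}\mu^j\rightharpoonup\bar H\,dy\,dt .$$
Here $\|w\|_{L^2(\Omega)}\le1$ and $\bar\xi,\bar H\in L^2_{loc}$.

We divide four identities by $\varepsilon_j$ and pass to the limit, using test functions $Y,\psi,\chi$ of $(y,t)$ and a vector $e\in S^\perp$. By (5.1), all terms quadratic in $z,\tau,H,v$ disappear, as do the terms containing $\mathcal D^j$ or $N^j-1$.

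- Identity (2.13) with $g=1$ gives $\int\bar H\cdot Y=0$. So $\bar H$ takes values in $S^\perp$.
- Identity (2.13) with $g=e\cdot z$, together with (2.4), gives $\int(e\cdot w)\operatorname{div}Y=-\int e\cdot\bar\xi Y$. So $\bar\xi=Dw$.
- Identity (1.2) with $X=(I-P)\psi$, where $\psi$ takes values in $S^\perp$, together with (2.5), gives $\int\mathbb A[Dw,D\psi]=-\int\bar H\cdot\psi$.
- In (2.10) take $\phi=\chi\,e\cdot z$. Since $\mathcal K(T)e=F(S_j)e+O(\tau)$, this gives $\int(\partial_t\chi\,e\cdot w+\chi\,e\cdot\mathcal M(S)\bar H)=0$.

Therefore
$$\partial_tw=M_0\operatorname{div}(\mathbb A\,Dw),\qquad M_0=S^\perp\mathcal M(S)|_{S^\perp}.\tag{5.2}$$
By Lemma 2.1, $M_0^{-1/2}w$ solves a constant-coefficient parabolic system satisfying the Legendre–Hadamard condition. The usual energy estimates give
$$|w|+|Dw|+|D^2w|+|\partial_tw|\le C\quad\text{on }D_{1/2}\times(-\tfrac12,1),\tag{5.3}$$
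with $C$ independent of the sequence.

**Step 2: strong convergence.** We claim that
$$\int\chi\,\big|z/\varepsilon_j-w(y,t)\big|^2d\mu^j\to0\qquad\text{for every }\chi\in C_c(Q_1).\tag{5.4}$$

We first exclude concentration. Let $\psi_j=\zeta^2|z|^2/\varepsilon_j^2$ with $\zeta\in C_c^1(Q_1)$. By (2.11) and (5.1), $\sup_t\int\psi_j\,d\mu_t^j\le C$. By (2.8) and (5.1), $\int\|\psi_j\|_{L^{m/(m-1)}(\mu_t^j)}dt\le C$. Hölder's inequality gives
$$\int\psi_j^{1+1/m}d\mu^j\le C.\tag{5.5}$$

Along a subsequence, the images of $\mu^j$ under $(x,t)\mapsto(y,t,z/\varepsilon_j)$ converge locally to $dy\,dt\otimes\nu_{y,t}$, where $\nu_{y,t}$ is a probability measure with barycentre $w(y,t)$. By (5.5), it remains to show that $\nu_{y,t}$ is a Dirac mass almost everywhere.

Let $g\in C_c^1(S^\perp)$, $g_j=g(z/\varepsilon_j)$ and $n_j=N^j_{g_j}$. Fix $R<1$ and a small $r>0$. Cover $D_R$ by finitely many disks $D_r(y_i)$ whose doubles have bounded overlap. Partition $D_R$ into sets $E_i\subset D_r(y_i)$, and set $n_j^r(y,t)=(n_j(\cdot,t)*\rho_r)(y_i)$ for $y\in E_i$. Since $|T\nabla g_j|\le C\tau/\varepsilon_j$, Lemma 2.2 and (5.1) give
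$$\big|\{|n_j-n_j^r|>s\}\cap\big(D_R\times(-R^2,R^2)\big)\big|\le C(\varepsilon_j^2+r)/s,\tag{5.6}$$
with $C$ independent of $j$ and $r$.

For fixed $r$ and $i$, (2.2) shows that the value of $n_j^r$ on $E_i$ differs by $o(1)$ in $L^1(dt)$ from
$$t\mapsto F(S_j)^{-1}\mu_t^{j,F}\big(g_j\,\rho_r(y-y_i)\big).$$
These functions are bounded in $BV(-R^2,R^2)$. This follows from (2.11), because $\varepsilon_j^{-1}|v|\mu^j$ and $|\mathcal D^j|$ have locally bounded mass. So $(n_j^r)_j$ is precompact in $L^1$, and by (5.6) the sequence $(n_j)$ is locally precompact in measure.

Since $|n_j|\le CN^j$ and $N^j\to1$ in $L^1_{loc}$, the sequence $(n_j)$ is in fact precompact in $L^1_{loc}$. Its weak limit is $\int g\,d\nu_{y,t}$, so it converges strongly to that function. The same holds for $g^2$. On $\{N^j=1\}$ we have $N^j_{g_j^2}=(N^j_{g_j})^2$. Hence
$$\int g^2d\nu_{y,t}=\Big(\int g\,d\nu_{y,t}\Big)^2\quad\text{a.e.}$$
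Using a countable dense set of functions $g$, we see that $\nu_{y,t}$ is a Dirac mass. This proves (5.4).

**Step 3: times near $1$, for oriented flows.** Let $\zeta=\zeta(y)\ge0$ be a cutoff supported in $D_{1/2}$ and equal to $1$ on $D_{1/4}$. Restrict the flows to $B_{7/8}$. We claim that, if they are oriented, then
$$\int\zeta^2|z|^2d\mu_t^j\le C\varepsilon_j^2\qquad\text{for a.e. }t\in(0,1).\tag{5.7}$$
The argument is a localized relative energy estimate (compare [LaSU]). We drop the index $j$ in this step.

By Lemma 3.2(iii), we can orient $S$ so that the projection of $\Gamma_t$ has multiplicity at least $1$. Let $\omega$ be as in (2.9). Apply (2.9) to $T_\xi$ with $\xi$ small. Since $D\Phi(0)=0$, the expansion of $\omega$ in the coordinates $(y,z)$ has no term with exactly one factor $dz^a$. Thus
$$\omega=F(S)\,dy^1\wedge\dots\wedge dy^m+\sum_{a<b}dz^a\wedge dz^b\wedge\omega_{ab}$$
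with constant forms $\omega_{ab}$. Since $\partial\Gamma_t=0$,
$$\big|\Gamma_t(\zeta^4dz^a\wedge dz^b\wedge\omega_{ab})\big|=\big|\Gamma_t(z^a\,d\zeta^4\wedge dz^b\wedge\omega_{ab})\big|\le C\int\zeta^3|z|\tau\,d\mu_t .$$
By (2.9) and $\|\Gamma_t\|\le\mu_t$, we have $\mu_t^F(\zeta^4)\ge\Gamma_t(\zeta^4\omega)+c\int\zeta^4\tau^2d\mu_t$. Put $\phi=\zeta^4+A\zeta^2|z|^2$, with $A\ge1$ a large constant. Young's inequality gives
$$\mathcal E(t):=\mu_t^F(\phi)-F(S)\int\zeta^4dy\ \ge\ \int\zeta^2|z|^2d\mu_t .$$

By (2.2) and (5.1), there is $s\in(-\frac12,0)$ with $\mathcal E(s)\le C\varepsilon^2$. By (2.3), $|\mathcal K\nabla\phi|\le C\sqrt\phi\,(\zeta\tau+|z|)$. So (2.11) and Young's inequality give
$$\mathcal E(t)-\mathcal E(s)\le\int_s^t\!\!\int\big(-c\phi|H|^2+C\zeta^2\tau^2+C|z|^2+C|f|^2\big)\,d\mu .$$
Now use (2.6) and $\zeta^2\le\sqrt\phi$ to absorb the term containing $\tau^2$. The right side is then at most $C\int(|z|^2+|f|^2)\,d\mu\le C\varepsilon^2$. This proves (5.7).

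**Step 4: conclusion.** Let $\ell(y)=w(0,t')+Dw(0,t')y$. Write the affine plane $\{z=\varepsilon_j\ell(y)\}$ as $x_j'+S_j'$, with $x_j'\in\tilde S_j^\perp$. By (5.3), $|x_j'|+|S_j'-S_j|\le C\varepsilon_j$. Also $|S_j'^\perp(x-x_j')|\le C|z-\varepsilon_j\ell(y)|$.

By (5.4) and (5.3),
$$\limsup_j\ \varepsilon_j^{-2}\eta^{-m-4}\int_{Q_\eta(x_j',t_j')}|S_j'^\perp(x-x_j')|^2d\mu^j\le C\eta^{-m-4}\int_{t'-\eta^2}^{t'+\eta^2}\!\!\int_{D_\eta}|w-\ell|^2\le C_2\eta^2 .$$
In the oriented case the cylinders may approach time $1$. The estimate still holds, because by (5.7) the times in $(1-\sigma,1)$ contribute at most $C_\eta\sigma$, with $\sigma$ arbitrary.

The constant $C_2$ depends on neither $\eta$ nor the sequence. Fix $\eta$ with $C_2\eta^2<\eta^{2\gamma}$. For large $j$, the mass bounds (3.3) for the new triple follow from Lemma 3.2(ii) and (iii). The bound on the forcing is immediate. ∎

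## 6. Proof of Theorem A

Put $r_0=\frac14$ and $r_k=\eta^kr_0$.

**Step 1: the initial scale.** We claim that, for small $\varepsilon_0$:

- $|S^\perp x|\le r_0/8$ on $\Sigma\cap\big(B_{3/4}\times(-\frac12,1)\big)$;
- (3.3) holds for $((y,s),r_0,S)$ whenever $y\in D_{1/2}$ and $-\frac14\le s\le\min(t_*,1-r_0^2)$.

Otherwise, apply Lemma 3.2 to a sequence of counterexamples with $\varepsilon\to0$. Choose times $s_j$ as in (b), with $s_j\to s\in[-1,-\frac12]$. For $0\le\zeta\le1$ and a.e. $t>s$, (3.2) gives
$$\vartheta(t)\int_S\zeta^2\le(2-\delta)\omega_m+C_\zeta(t-s).$$
Hence $\vartheta(s+)\le1$. If $\vartheta(t)=0$ for some $t<\frac12$, then $\mu^j(B_{3/4}\times(t,1))\to0$, and Lemma 3.1 contradicts (c). So $\vartheta=1$ on $(-\frac12,\frac12)$, and $\vartheta\le1$ afterwards. Lemma 3.2 now gives both claims for large $j$, a contradiction.

**Step 2: iteration.** Let $Z=(y,t)\in D_{1/2}\times(-\frac14,t_*)$, and put $t_k=\min(t,1-r_k^2)$. Then $(t_{k+1}-t_k)/r_k^2\in[0,1-\eta^2]$, and this quotient is $0$ when $t_*=\frac14$.

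Start with $x_0=y$ and $S_0=S$. For $\varepsilon'=C\varepsilon$ with $C$ large, the triple $((x_0,t_0),r_0,S_0)$ is $\varepsilon'$-flat and $r_0^\gamma\|f\|\le\kappa_1\varepsilon'$. Iterate Proposition 5.1 with $\tilde S=S$. This gives $X_k=(x_k,t_k)$ and $S_k$ such that $Sx_k=y$ and $(X_k,r_k,S_k)$ is $\eta^{k\gamma}\varepsilon'$-flat. The increments are summable, so there are limits $x(Z)=y+u(Z)$ and $S(Z)$ with
$$|x_k-x(Z)|\le C\varepsilon r_k^{1+\gamma},\qquad|S_k-S(Z)|\le C\varepsilon r_k^\gamma.\tag{6.1}$$
The lower bound in (3.3) shows that $(x(Z),t)\in\Sigma$.

**Step 3: $\Sigma$ is the graph of $u$.** We claim that
$$(x,s)\in\Sigma,\quad|x|<\tfrac34,\quad|(Sx,s)-Z|\le r_k/8\quad\Longrightarrow\quad|x-x_k|\le r_k/2.\tag{6.2}$$
We show that $|x-x_i|\le r_i/2$ by induction on $i\le k$. The case $i=0$ is Step 1. If the bound holds for some $i<k$, then (3.4) with $\sigma=\eta/16$ gives $|S_i^\perp(x-x_i)|\le r_{i+1}/16$. Since $|S_i-S|\le\frac12$, it follows that $|x-x_i|\le r_k/4+r_{i+1}/8$. By (6.1), $|x-x_{i+1}|\le r_{i+1}/2$ when $\varepsilon_0$ is small. This proves (6.2).

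In particular, $(x(Z),t)$ is the only point of $\Sigma$ above $Z$ with $|x|<\frac34$.

**Step 4: the estimate (1.4).** By (3.5), if $(0,1,S)$ is flat enough, every affine map $\ell:S\to\mathbb R^d$ satisfies
$$|\ell(0)|^2+|D\ell|^2\le C\int_{Q_1}|\ell(Sx)|^2d\mu.\tag{6.3}$$

Let $r_{k+2}<|Z-Z'|\le r_{k+1}$, and use primes for the objects attached to $Z'$. By (6.1), (6.2) and the definition of $t_k$, we have $Q_{r_{k+1}}(X'_{k+1})\subset Q_{r_k}(X_k)$. On $S'_{k+1}$ define $\ell(a)=S_k^\perp(x'_{k+1}+a-x_k)$. Then
$$\big|\ell\big(S'_{k+1}(x-x'_{k+1})\big)\big|\le|S_k^\perp(x-x_k)|+|S'^\perp_{k+1}(x-x'_{k+1})|.$$
Apply the rescaled form of (6.3) in the smaller cylinder, and use the flatness of both triples. This gives
$$|S_k^\perp(x'_{k+1}-x_k)|+r_k|S_k-S'_{k+1}|\le C\varepsilon r_k^{1+\gamma}.$$
By (6.1),
$$\big|S(Z)^\perp(x(Z')-x(Z))\big|+|Z-Z'|\,|S(Z)-S(Z')|\le C\varepsilon|Z-Z'|^{1+\gamma}.$$
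For $|Z-Z'|>r_1$ the same bound follows from (6.1) with $k=0$. Hence $S(Z)$ is the graph of $Du(Z)$, we have $|u|+|Du|\le C\varepsilon$, and (1.4) holds.

Fix a good time $t$. At $\mathcal H^m$-a.e. point $x=x(Z)$ of the graph, the blow-ups of $\mu_t^F$ converge to $\theta_t(x)F(S(Z))\mathcal H^m\llcorner S(Z)$. By (3.3) and (6.1), $0<\theta_t(x)\le\frac32$. So the multiplicity is one.

**Step 5: smoothness when $f=0$.** In this case we may choose $p,q$ with $\gamma=\frac34$. Rewrite the graph in adapted coordinates as $z=u(y,t)$; the estimates persist. Put $h=\Phi(Du)$, so that $P_\#\mu_t^F=h\,dy$. Put $W=S^\perp-Du\,P$. The kernel of $W$ is the tangent plane, so $W\mathcal K^*=FW$.

Let $u_r$ and $h_r$ be parabolic mollifications at scale $r$, with a kernel that is even in $y$. Locally,
$$|u-u_r|\le Cr^{1+\gamma},\quad|\partial_tu_r|\le Cr^{\gamma-1},\quad|h-h_r|\le Cr^\gamma,\quad|\partial_th_r|+|Dh_r|\le Cr^{\gamma-2}.$$
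In (2.10) take $\phi=\chi\,h_r^{-1}\,e\cdot(z-u_r)$, with $\chi(y,t)$ a test function and $e\in S^\perp$. Since $\phi\to0$ uniformly on $\Sigma$, the left side tends to $0$. The terms in which $\chi h_r^{-1}$ is differentiated are $O(r^{2\gamma-1})$. So is the error made by replacing $h/h_r$ by $1$ in the term containing $\partial_tu_r$. Letting $r\to0$ gives
$$\partial_tu=Wv\in L^2_{loc}.$$

By (1.2) and (2.1), $\operatorname{div}D\Phi(Du)\in L^2_{loc}$. Since $Du$ is small, difference quotients and Gårding's inequality give $D^2u\in L^2_{loc}$. We may therefore integrate by parts in (1.2), which gives the classical formula $H=JW^*\operatorname{div}D\Phi(Du)$. Thus $u$ is a strong solution of
$$\partial_tu=J\,W\mathcal MW^*\operatorname{div}D\Phi(Du).$$
Regard this as a linear system for $u$ in non-divergence form. Its coefficients are Hölder continuous and uniformly close to those of (5.2). Interior $L^p$ and Schauder theory for parabolic systems [LSU, Chapter VII], applied in backward cylinders and iterated, gives smoothness and the stated bounds. ∎

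## 7. Partial regularity

**Proof of Theorem B.** Let $t_0$ be a good time, so that $\lambda(U\times\{t_0\})=0$. We first show that
$$\beta(r):=r^{-m}\lambda(Q_r(x,t_0))\to0\quad\text{as }r\to0,\qquad\text{for }\mathcal H^m\text{-a.e. }x.\tag{7.1}$$
Let $U''\Subset U'\Subset U$ and $a>0$. By Vitali's lemma, for small $s$ the set of $x\in U''$ with $\limsup\beta>a$ has $\mathcal H^m_{10s}$-measure at most $Ca^{-1}\lambda\big(U'\times(t_0-s^2,t_0+s^2)\big)$. This tends to $0$ with $s$, which proves (7.1).

For $\mathcal H^m$-a.e. $x\in U$, the blow-ups of $\mu^F_{t_0}$ at $x$ converge to $\theta F(S)\mathcal H^m\llcorner S$ for some $S\in G$, where $\theta=\theta_{t_0}(x)\in\{0,1,2,\dots\}$. Fix such a point at which (7.1) also holds. Put
$$A(r)=r^{-m}\sup_{|t-t_0|<r^2}\mu_t(B_r(x)).$$
This is finite for small $r$ by (2.12).

For $\phi\in C_c^1(B_1)$ let $\phi_r=\phi((\cdot-x)/r)$. By (2.11) and Cauchy–Schwarz,
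$$\sup_{|t-t_0|<r^2}r^{-m}\big|\mu_t^F(\phi_r)-\mu_{t_0}^F(\phi_r)\big|\le C_\phi\Big(\beta(r)+\sqrt{\beta(r)A(r)}\Big).\tag{7.2}$$
In particular $A(r/2)\le C_x(1+\sqrt{A(r)})$ for small $r$. So $A$ is bounded along dyadic radii, and the right side of (7.2) tends to $0$ along them. The parabolic blow-ups at $(x,t_0)$ along these radii therefore converge to the static plane $S$ with multiplicity $\theta$, locally uniformly in time. Their forcing norms tend to $0$.

If $\theta=0$, Lemma 3.1 gives $(x,t_0)\notin\Sigma$. If $\theta=1$, the blow-ups eventually satisfy (a)–(d), so $(x,t_0)$ is regular by Theorem A. ∎

**Proof of Corollary C.** The main theorems of [ADMS, §1.3] state that, under these hypotheses, the reduced boundaries $\partial^*E(t)$ form a unit-density flow with $F=\varphi$, $\mathcal M=\mathfrak m(\nu)I$ and $f=0$. They also give $D_{x,t}\chi_E=(-\nu,v\cdot\nu)\mu$. Hence $\operatorname{spt}D_{x,t}\chi_E=\Sigma$, and Theorem B applies. ∎

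## 8. Proof of Theorem D

We construct a half-line with a loop attached to its end, which translates along the half-line and consumes it.

Write $\mathbb R^3=\mathbb C\times\mathbb R$ and $e=(0,1)$. In terms of latitude $\beta$ and longitude $\psi$, consider the orthonormal frame
$$\mathbf t=(\cos\beta\,e^{i\psi},\sin\beta),\qquad n_1=(-\sin\beta\,e^{i\psi},\cos\beta),\qquad n_2=(ie^{i\psi},0).$$

**The network.** Let $j_0$ be a zero of the Bessel function $J_0$, and put $\psi(\beta)=j_0\cos6\beta$. Define a curve starting at the origin by
$$x'(\beta)=\big(e^{i\psi(\beta)},\tan\beta\big),\qquad-\tfrac\pi6\le\beta\le\tfrac\pi6 .$$
It returns to the origin, because $\tan$ is odd and $\int_{-\pi/6}^{\pi/6}e^{i\psi}d\beta=\frac\pi3J_0(j_0)=0$. Its unit tangent is $\mathbf t$.

Let $\mathcal N$ be the union of this loop and the ray $\{se:s\ge0\}$. The three outgoing unit tangents at the origin balance:
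$$\mathbf t(-\tfrac\pi6)-\mathbf t(\tfrac\pi6)+e=0.$$
So the first variation of length has no singular part. Distinct points of the loop at the same height have parameters $\pm\beta$, and by analyticity they coincide for only finitely many $\beta$. So $\mathcal N$ has unit density.

**The mobility.** On the loop,
$$H=\cos\beta\,(n_1+b\,n_2),\qquad T^\perp e=\cos\beta\,n_1,\qquad\text{where }b(\beta)=\psi'(\beta)\cos\beta .$$
Extend $b$ to a smooth odd function of $\beta$ that vanishes near $\pm\pi/2$. On the unit sphere define
$$\mathcal M=I+b^2\,n_1\otimes n_1-b\,(n_1\otimes n_2+n_2\otimes n_1).$$
This is smooth and symmetric. It is positive definite, since its block on the span of $n_1,n_2$ has determinant $1$ and positive trace. Under $\mathbf t\mapsto-\mathbf t$ we have $n_1\mapsto n_1$, $n_2\mapsto-n_2$ and $b\mapsto-b$. So $\mathcal M$ is well defined on $G$.

Since $\mathcal M(n_1+bn_2)=n_1$, we have $\mathcal MH=T^\perp e$ on the loop. On the ray both sides vanish.

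**The flow.** Let $\mu_t$ be length measure on $\mathcal N+te$, and let $v=T^\perp e=\mathcal MH$. By (1.2) with $X=\phi e$, and since $H$ is normal,
$$\frac d{dt}\mu_t(\phi)=\int\big(\partial_t\phi+e\cdot\nabla\phi\big)d\mu_t=\int\big(\partial_t\phi+v\cdot T^\perp\nabla\phi-\phi H\cdot v\big)d\mu_t .$$
As $\mathcal K(T)=T^\perp$, this is (1.3) with equality.

For small $s>0$, the parabolic rescaling $s\mathcal N+s^{-1}(t-1)e$ is again a flow. It lies within $Cs$ of the line $S=\mathbb Re$, and its mass in $B_1$ is at most $2+Cs$. It coincides with $S$ in $B_1$ for $t\le1-2s$. So (a)–(d) hold when $s$ is small depending on $\varepsilon$. Its triple junction converges to the origin as $t\uparrow1$. ∎
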